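# Tournament isomorphism in time $n^{o(\log n)}$ and its dependence on the VC dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** Raßmann and Schweitzer showed that isomorphism of tournaments of VC dimension $d$ can be decided in time $n^{O(d\log d)}$, and Neuen showed that the problem is fixed-parameter tractable. For arbitrary tournaments, the best bound has been $n^{O(\log n)}$ since the work of Babai and Luks in 1983.

For every $\varepsilon>0$, we give a deterministic algorithm with running time $2^{O(d^{5/3+\varepsilon})}n^{O(1)}$. As $d\le\log n$, isomorphism of arbitrary tournaments can be decided in time $n^{O((\log n)^{2/3+\varepsilon})}$.

As part of the proof, we reduce isomorphism in VC dimension $d$, in polynomial time, to isomorphism of tournaments of order $2^{O(d)}$. Hence a running time of $2^{O(d)}n^{O(1)}$ is possible if and only if tournament isomorphism is in P.

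**Statement of AI use.** The proofs and the text were produced by an AI model.

## 1 Introduction

No automorphism of a tournament can swap two vertices. Its automorphism group therefore has odd order and is solvable [8]. Babai and Luks [3] used this to test tournament isomorphism in time $n^{O(\log n)}$. They fix a vertex, try all $n$ images, and recurse on its two neighborhoods. In other words, they pay a factor of $n$ to halve the instance.

Faster algorithms are known for restricted classes. Raßmann and Schweitzer [15] obtained time $n^{O(d\log d)}$ for VC dimension $d$. Neuen [14] then obtained time $2^{2^{O(k^2)}}n^{O(1)}$ for tournaments that exclude a subtournament of order $k$. For VC dimension $d$ this applies with $k=2^{\Theta(d)}$ and gives a triply exponential dependence on $d$. Neither result improves the bound for arbitrary tournaments.

**Our result.** For every fixed $\varepsilon>0$, we compute the isomorphisms between tournaments of order $n$ and VC dimension $d$ in time
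$$2^{O(d^{5/3+\varepsilon})}\,n^{O(1)}$$
(Theorem 6.3). This is polynomial even for $d\le(\log n)^{0.59}$. The bound combines two results:

- an algorithm for all tournaments with running time $n^{O((\log n)^{2/3+\varepsilon})}$ (Theorem 5.3);
- a polynomial-time Turing reduction from VC dimension $d$ to order $2^{O(d)}$ (Theorem 6.2).

The order $2^{O(d)}$ matches the general inequality $d\le \log n$. Thus the best dependence on $d$ is determined by the complexity of unrestricted tournament isomorphism. We do not decide whether that problem is in P.

**Techniques.** Both algorithms use only the Weisfeiler–Leman algorithm and standard routines for solvable groups. The new work lies in the analysis.

For the reduction, we place the vertices on a sphere so as to maximize a Gaussian energy. The maximizer is an eigenvector of its own Gaussian kernel. This turns a packing bound at one scale, which the VC dimension supplies, into a packing bound at every scale.

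For the general algorithm, we show that in the critical case $O(\lambda)$ fixed vertices define a set whose size lies between $2^{\lambda^2}$ and $n/2^{\lambda^2}$. A factor of $n^{O(\lambda)}$ then shrinks the instance by about $2^{\lambda^2}$, where halving achieves $2^{O(\lambda)}$. If no such set exists, the vertices carry a notion of dimension and definable relations are quasirandom. A parity argument then yields a partial Latin square. From it we construct two vertices that are related to each other in the same way, which is impossible in a tournament.

**Further related work.** The group-theoretic recursion in Section 5.1 is due to Babai and Luks [3], Arvind, Ponomarenko and Ryabov [1], and Grohe and Neuen [9]. Section 6 follows the strategy of [9, 14]. In particular, the use of closest pairs in an embedding is taken from Neuen [14], who traces it to Evdokimov and Ponomarenko. We replace his bound on the dimension of the embedding by Lemma 3.1.

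Section 4.1 develops finite versions of algebraic closure, strong types and the independence theorem from model theory; see Cherlin and Hrushovski [7] and Tao's algebraic regularity lemma [16]. The final step of Section 4 is inspired by self-correction of linear functions [4]. Antisymmetric colorings of tuples have also been studied for polynomial factoring [12].

For general graphs, Babai's quasipolynomial bound [2] is improved to $n^{O(\log n)}$ in a recent preprint of Hajiaghayi and JafariRaviz [10].

## 2 Preliminaries

**General notation.** We write $\log$ for the binary logarithm and $\|F\|$ for the operator norm of a matrix. For a vertex $v$ of a tournament $T$ on $V$, the vector $s_v\in\mathbb R^V$ is $1$ on $N^+(v)$, $-1$ on $N^-(v)$ and $0$ at $v$. Juxtaposition denotes concatenation of tuples, and $S\subseteq S'$ means that every entry of $S$ occurs in $S'$.

**VC dimension.** The VC dimension of $T$ is the largest size of a set $Y\subseteq V$ each of whose subsets has the form $N^+(v)\cap Y$. It is at most $\log|V|$ and does not increase in subtournaments.

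**Lemma 2.1** (Haussler [11]). *Let a family of subsets of an $N$-element set have VC dimension at most $d$, and let any two members differ in at least $k$ elements, where $1\le k\le N$. Then the family has at most $e(d+1)(2eN/k)^d$ members.*

**Schemes.** A *scheme*, or homogeneous coherent configuration, on a set $X$ is a partition of $X^2$ into *colors* with two properties. First, the diagonal is a color. Second, the color of $(x,y)$ determines the color of $(y,x)$ and the number of $z$ for which $(x,z)$ and $(z,y)$ have any two prescribed colors. We use the following standard facts [6].

For a union $R$ of colors, the size of $R(x)=\{y:(x,y)\in R\}$ is independent of $x$. It is called the *valency* of $R$ and equals the valency of the converse relation. Hence the connected components of $R$ are strongly connected.

A *congruence* is an equivalence relation that is a union of colors. For example, the components of $R$ define a congruence. All classes of a congruence have the same size, and the coloring restricts to a scheme on each class. The colors of a congruence of this restriction also form a congruence of the whole scheme.

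The real matrices that are constant on colors form the *algebra* $\mathcal A$ of the scheme. It is closed under products and transposes. Its members have constant diagonal and constant, equal row and column sums. It contains the spectral projectors of its symmetric members and the square roots of its positive semidefinite members.

**Types.** Given tournaments $T,T'$ of order $n$ and $K\ge3$, the Weisfeiler–Leman algorithm assigns in time $n^{O(K)}$ a *type* $\operatorname{tp}(u)$ to every tuple $u$ of at most $K$ vertices of either tournament [5]. Isomorphisms preserve types, and the following hold.

- **(T1)** Tuples of the same type have the same length, equalities and arcs. They still have the same type after entries are permuted, repeated or deleted in the same way.
- **(T2)** If $u,v$ have the same type and length less than $K$, then every type occurs equally often among the tuples $ux$ and among the tuples $vx$.

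Thus a quantity obtained from types by counting or maximizing over further vertices is again determined by a type, as long as at most $K$ vertices are involved.

The type of $u$ *over* $S$ is $\operatorname{tp}(Su)$. A *class over $S$* is a maximal set of vertices with the same type over $S$. For $|S|\le K-3$, the types of pairs over $S$ form a scheme on each class. In particular, each class induces a regular tournament. Therefore
$$\text{classes, and the classes of their congruences, have odd size.}\tag{1}$$

**Solvable cosets.** A *solvable coset* is a set of bijections $\varphi\circ\Gamma$, where $\Gamma$ is a solvable permutation group. It is given by $\varphi$ and generators of $\Gamma$. For tournaments, $\operatorname{Iso}(T,T')$ is empty or a solvable coset [8].

**Lemma 2.2** ([3, 13]; see [15, Lemma 2.3]). *Given a solvable coset and two colored sets, colored digraphs or hypergraphs, the isomorphisms that lie in the coset can be computed in polynomial time.*

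Vertex and arc colors of the input can thus be enforced at the end, so we ignore them.

## 3 Embeddings of schemes

Fix a scheme on $X$ with $N=|X|\ge2$. An *embedding* is a matrix $\varphi\in\mathcal A$ with zero row sums whose rows $\varphi_x$ are unit vectors. Then $\sum_x\varphi_x=0$, so the relation $\varphi_x=\varphi_y$ is a congruence different from $X^2$. For embeddings $\varphi,\psi$, the inner product $\langle\varphi_x,\psi_y\rangle$ depends only on the color of $(x,y)$.

### 3.1 Packing at every scale

The proof of our first lemma combines an extremal choice with Maurey's sampling argument and Fano's inequality.

**Lemma 3.1.** *For every $\gamma\in(0,1)$ there is a constant $c$ with the following property. Let $L\ge2$, and suppose that some embedding $\varphi$ satisfies $\langle\varphi_x,\varphi_y\rangle\ge\gamma$ for at least a $1/L$ fraction of all pairs. Then there is an embedding $\psi$ such that, for all $x\in X$ and $\rho>0$, every set of rows of $\psi$ that have pairwise distances at least $\rho$ and lie within distance $2\rho$ of $\psi_x$ has size at most $L^c$.*

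*Proof.* Let $\mathcal G$ be the compact set of positive semidefinite matrices in $\mathcal A$ with unit diagonal and zero row sums. Put $\beta=(2/\gamma)\ln L$, and let $G\in\mathcal G$ maximize
$$\Phi(G)=\mathbb E_{x,y}\,e^{\beta G(x,y)}.$$
The hypothesis gives $\Phi(G)\ge e^{\beta\gamma}/L=e^{\beta\gamma/2}$. We take $\psi=G^{1/2}$.

The matrix $W(x,z)=e^{\beta G(x,z)}/(N\Phi(G))$ is a symmetric stochastic member of $\mathcal A$. Let $\kappa\le1$ be its largest eigenvalue on $\mathbf 1^\perp$. As $\Phi$ is convex and its gradient at $G$ is a positive multiple of $W$, the matrix $G$ also maximizes $\operatorname{tr}(WG')$ over $G'\in\mathcal G$. This trace is at most $\kappa N$, with equality exactly if $WG'=\kappa G'$. Equality is attained by a multiple of the projector onto the $\kappa$-eigenspace in $\mathbf 1^\perp$. Hence $WG=\kappa G$ and $W\psi=\kappa\psi$.

View the rows $W_y$ as probability distributions. The relative entropy of $W_y$ with respect to the uniform distribution is $\beta\kappa-\ln\Phi(G)$. It is nonnegative, so $\kappa\ge\gamma/2$. Moreover,
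$$D(W_y\,\|\,W_x)=\beta\sum_zW(y,z)\bigl(G(y,z)-G(x,z)\bigr)=\tfrac12\beta\kappa\,|\psi_x-\psi_y|^2 .$$

Consider $k$ rows as in the statement; we may assume $\rho\le2$. Choose one of them, $\psi_y$, uniformly at random, and draw $j=\lceil32/(\gamma\rho)^2\rceil$ independent samples $z_i$ from $W_y$. The vector $(\kappa j)^{-1}\sum_i\psi_{z_i}$ has mean $\psi_y$ and mean squared error at most $1/(\kappa^2j)\le\rho^2/8$. So the samples identify the chosen row with probability at least $1/2$.

The mutual information between $y$ and the samples is at most $j\max_yD(W_y\|W_x)\le2j\beta\rho^2$. Fano's inequality now gives
$$\tfrac12\ln k-\ln2\le2\beta(32/\gamma^2+4).\qquad\square$$

### 3.2 Gapped schemes are quasirandom

Given $L$, call a pair *far* if its color has valency at least $N/L$. The scheme is *$L$-gapped* if each point is far from all but at most $\sqrt N$ points, and each congruence other than $X^2$ has classes of size at most $\sqrt N$. Call $F\in\mathcal A$ *balanced* if it has zero row sums and entries in $[-1,1]$.

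**Lemma 3.2.** *Fix $\varepsilon>0$, let $\lambda$ be a sufficiently large integer, and put $L=2^\lambda$ and $M=2^{\lambda^2}$. In an $L$-gapped scheme with $\log N\ge\lambda^{3+\varepsilon}$, every balanced $F$ satisfies $\|F\|\le M^{-24}N$, and $|FF^{\mathsf T}(x,y)|\le M^{-50}N$ for all far pairs $(x,y)$.*

*Proof.* Let $\alpha$ be the maximum of $\langle\varphi_x,\psi_y\rangle$ over all embeddings $\varphi,\psi$ and far pairs $(x,y)$. Since $-\psi$ is also an embedding, $\alpha$ bounds the absolute values too. A balanced $F$ is an embedding multiplied by a scalar of size at most $\sqrt N$. Hence $|FF^{\mathsf T}(x,y)|\le\alpha N$ on far pairs, and summing along a row gives
$$\|F\|^2\le(\alpha+N^{-1/2})N^2.\tag{2}$$
It therefore suffices to derive a contradiction from $\alpha>M^{-50}$.

For even $\ell$, the kernel
$$h(u,v)=\Bigl(\frac{3+\langle u,v\rangle/\alpha}{4}\Bigr)^{\ell}$$
is positive semidefinite and nonnegative, and it is at most $\alpha^{-\ell}$ on the unit ball. Let $\varphi,\psi$ be embeddings. For $\mathbf x\in X^p$ put $\bar{\mathbf x}=\frac1p\sum_i\varphi_{x_i}$. For every $w:X^p\to\{0,1\}$, the Cauchy–Schwarz inequality gives
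$$\bigl(\mathbb E\,w(\mathbf x)h(\bar{\mathbf x},\psi_y)\bigr)^2\le\mathbb E\,w(\mathbf x)w(\mathbf x')h(\bar{\mathbf x},\bar{\mathbf x}')\cdot\mathbb E\,h(\psi_y,\psi_{y'}),$$
where all variables are independent and uniform. We always choose $p,\ell$ so that $p^2\alpha^{-\ell}\le N^{1/4}$. Then the last factor is at most $2$, and
$$\bigl(\mathbb E\,w(\mathbf x)h(\bar{\mathbf x},\psi_y)\bigr)^2\le2\,\mathbb E\bigl[w(\mathbf x)h(\bar{\mathbf x},\bar{\mathbf x}')\,\mathbf 1_{\text{all }(x_i,x'_k)\text{ are far}}\bigr]+2N^{-1/4}.\tag{3}$$

Fix an even constant $q\ge10$ with $\log(2q)/\log(q/3)<1+\varepsilon/2$.

*Case 1: $\alpha\ge L^{-3q^2}$.* We first show that $\langle\varphi_x,\varphi_{x'}\rangle<1/32$ for every embedding $\varphi$ and far pair $(x,x')$. Otherwise Lemma 3.1 gives an embedding in which doubling the radius of an open ball multiplies its number of points by at most $L^c$. Here the number of points is independent of the center. Very small balls are congruence classes and have at most $\sqrt N$ points. So some ball has size in $(\sqrt N,L^c\sqrt N]$. But its size is the valency of a union of colors, and is thus at most $\sqrt N$ or at least $N/L$.

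Now choose $\varphi,\psi$ and a color $R$ of far pairs such that $\langle\varphi_x,\psi_y\rangle=\alpha$ for $x\in R(y)$. Let $\xi_y$ be the average of $\varphi_x$ over $x\in R(y)$. Then $|\xi_y|^2\le1/32+L/\sqrt N\le1/16$. The matrix $\xi$ is a multiple of an embedding, so $\langle\xi_y,\varphi_z\rangle\le\alpha/4$ whenever $(y,z)$ is far.

Take $p=1000\lambda$ and $\ell=40p\lambda$. This is admissible because $\ell\log(1/\alpha)=O(\lambda^3)$. Put $w(\mathbf x)=1$ exactly if at most an $L^{-10}$ fraction of all $z$ satisfy $\langle\bar{\mathbf x},\varphi_z\rangle\ge\alpha/2$.

Fix a far pair $(y,z)$ and draw $\mathbf x$ from $R(y)^p$. Replace $\langle\varphi_{x_i},\varphi_z\rangle$ by $0$ when $(x_i,z)$ is not far. This changes some term with probability at most $pL/\sqrt N$. The new terms lie in $[-\alpha,\alpha]$ and have mean at most $\alpha/3$. By Hoeffding's inequality,
$$\Pr\bigl[\langle\bar{\mathbf x},\varphi_z\rangle\ge\alpha/2\bigr]\le e^{-p/72}+pL/\sqrt N\le L^{-10}/4 .$$
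By averaging over $z$ and Markov's inequality, $w=1$ on at least half of $R(y)^p$. Since $h(\bar{\mathbf x},\psi_y)=1$ on $R(y)^p$, the left side of (3) is at least $L^{-2p}/4$.

On the right side, suppose that all pairs $(x_i,x'_k)$ are far. If $\langle\bar{\mathbf x},\bar{\mathbf x}'\rangle\ge3\alpha/4$, then $\langle\bar{\mathbf x},\varphi_{x'_k}\rangle\ge\alpha/2$ for at least half of the indices $k$. For $w(\mathbf x)=1$ the latter has probability at most $2^pL^{-5p}$, and $h\le 1$. If $\langle\bar{\mathbf x},\bar{\mathbf x}'\rangle<3\alpha/4$, then $h\le(15/16)^\ell\le L^{-3p}$. So the right side is at most $6L^{-3p}$, a contradiction.

*Case 2: $\alpha<L^{-3q^2}$.* For embeddings $\varphi,\psi$ and a far pair $(x,y)$, put
$$t(x,y)=\tfrac14\bigl(1-\langle\varphi_x,\psi_y\rangle/\alpha\bigr)\in[0,\tfrac12].$$
Let $f_j^{\varphi\psi}\in\mathcal A$ equal $e^{-jt}$ on far pairs and $0$ elsewhere. Let $m(j)$ be the largest mean of $f_j^{\varphi\psi}$ over all $\varphi,\psi$. The choice of $\alpha$ gives $m(j)\ge1/L$. The mean of $\langle\varphi_x,\psi_y\rangle$ over all pairs is zero, so the mean of $t\cdot\mathbf 1_{\rm far}$ is at least $1/5$. Since $e^{-t}\le1-t/2$, we get $m(j)\le0.9$ for $j\ge1$.

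Let $j$ be a positive integer with $q^2j\le\lambda^{1+\varepsilon/2}$. Apply (3) with $p=q$, $\ell=q^2j$, $w=1$, and embeddings attaining $m(2qj)$. This is admissible because $\log(1/\alpha)\le50\lambda^2$. From $e^{-2t}\le1-t\le e^{-t}$ on $[0,\frac12]$ we obtain
$$m(2qj)^{2q}\le2\,\mathbb E\prod_{i,k\le q}f_j^{\varphi\varphi}(x_i,x'_k)+2N^{-1/4}.$$

Replace the $q^2$ factors by their mean, one at a time. When all variables except $x_i,x'_k$ are fixed, the other factors form a function of $x_i$ times a function of $x'_k$, both with values in $[0,1]$. By (2), each replacement therefore costs at most $2L^{-3q^2/2}$. It follows that $m(2qj)^{2q}\le4\,m(j)^{q^2}$, and so $m(2qj)\le m(j)^{q/3}$.

Let $i$ be least with $(q/3)^i\ge7\lambda$. By the choice of $q$, we may apply the last inequality for $j=1,2q,\dots,(2q)^{i-1}$. This gives $m((2q)^i)\le0.9^{7\lambda}<1/L$, a contradiction. $\square$

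## 4 Definable sets of intermediate size

This section proves the structural result behind the general algorithm.

**Theorem 4.1.** *Fix $\varepsilon>0$ and let $\lambda$ be a sufficiently large integer. Put $L=2^\lambda$, $M=2^{\lambda^2}$ and $K=50\lambda$. Let $T$ be a tournament of order $n$ with $\log n\ge2\lambda^{3+\varepsilon}$. Suppose that all vertices have the same type, that the scheme on $V$ has only the two trivial congruences, and that all its off-diagonal colors have valency at least $n/L$. Then there are a tuple $S$ with $|S|<K$ and a union $Z$ of classes over $S$ such that $M<|Z|<n/M$.*

For the rest of the section we suppose that this fails, that is,
$$\text{every union of classes over a tuple has size at most }M\text{ or at least }n/M.\tag{H}$$
We apply the lemmas below only to tuples of length at most $40\lambda$, and their proofs add at most $3\lambda+O(1)$ entries. Thus $K$ is never exceeded, and we leave the length restrictions implicit.

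### 4.1 Dimension and blocks

A vertex is *free over $S$* if its class over $S$ has size at least $n/M$. Let $\operatorname{acl}(S)$ be the set of the other vertices. Adding its classes one at a time and using (H), we see that $|\operatorname{acl}(S)|\le M$. Hence any set of more than $M$ vertices contains a vertex that is free over a given tuple.

For a tuple $u$ of length $k$, let $\dim(u/S)$ be the number of $i$ for which $u_i$ is free over $Su_1\cdots u_{i-1}$. If this number is $r$, then by (T2) the number of tuples with the type of $u$ over $S$ lies in $[n^rM^{-r},n^rM^{k-r}]$. These intervals are disjoint, because $M^{K+1}<n$. So the dimension does not depend on the order of the entries. It satisfies $\dim(uv/S)=\dim(u/S)+\dim(v/Su)$ and cannot increase when $S$ grows. In particular, $\operatorname{acl}(Sx)=\operatorname{acl}(S)$ for $x\in\operatorname{acl}(S)$. We call $u$ *independent over $S$* if $\dim(u/S)=k$.

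Consider a class of free vertices over $S$, and the congruences on it whose classes have more than $M$ elements. By (H), these congruence classes have at least $n/M$ elements. The intersection of two such congruences has at most $M^2$ classes, each of size at least $n/M^3>M$. So there is a finest such congruence. Its classes are the *blocks over $S$*, and we write $\operatorname{bl}(y/S)$ for the block containing $y$. Blocks have the following properties.

- There are at most $M$ blocks over $S$, and they have odd size by (1).
- In the scheme on a block $X$, every congruence other than $X^2$ has classes of size at most $M$.
- By (T2), $\operatorname{tp}(Syy')$ determines whether $y,y'$ lie in one block over $S$.
- If $S\subseteq S'$, every block over $S'$ lies in a block over $S$. Indeed, on a class of free vertices over $S'$, the blocks over $S$ induce a congruence with at most $M$ classes.

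**Lemma 4.2.** *In the scheme on a block $X$, every balanced matrix $F$ satisfies $\|F\|\le M^{-12}|X|$.*

*Proof.* Suppose not. As $\operatorname{tr}(FF^{\mathsf T})\le|X|^2$, the top eigenspace of $FF^{\mathsf T}$ has dimension $D<M^{24}$. A multiple of its projector is an embedding $\varphi$ of rank $D$. At most $M$ points share any row of $\varphi$.

Let $X$ be a block over $S$. If its scheme has a color $R$ of valency strictly between $M$ and $|X|/L$, choose $x\in X$ and pass to a block over $Sx$ inside $R(x)$. Repeat this as long as possible. Since $L^\lambda=M$, we stop within $\lambda$ steps, at a block $X'\subseteq X$. Its scheme is $L$-gapped, and $\log|X'|\ge\lambda^{3+\varepsilon}$.

The vectors $\varphi_x$ with $x\in X'$ are not all equal, and their inner products are constant on the colors of $X'$. Subtract their mean and scale them to unit length. The resulting Gram matrix is balanced, has trace $|X'|$, and has rank at most $D$. Its norm thus exceeds $M^{-24}|X'|$, contrary to Lemma 3.2. $\square$

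Put $\eta=M^{-3}$.

**Lemma 4.3.** *Let $S\subseteq S'$, and let $x$ be free over $S'$ or lie in $\operatorname{acl}(S)$. Let $Y$ be a block over $S$, let $Y'\subseteq Y$ be a block over $S'$, and let $Z\subseteq Y$ be a union of blocks over $Sx$. Then*
$$\left|\frac{|Z\cap Y'|}{|Y'|}-\frac{|Z|}{|Y|}\right|\le\eta .$$

*Proof.* Let $x^*$ be uniform in the class of $x$ over $S$. For $y,y'\in Y$, let $H(y,y')$ be the probability that $y,y'$ lie in one block over $Sx^*$. Then $H$ belongs to the algebra of $Y$, and subtracting its mean from all entries makes it balanced. For the function $g=\mathbf 1_{Y'}-|Y'|/|Y|$ on $Y$, Lemma 4.2 gives
$$\mathbb E_{x^*}\sum_B\Bigl(|B\cap Y'|-\frac{|B||Y'|}{|Y|}\Bigr)^2=g^{\mathsf T}Hg\le M^{-12}n^2,$$
where $B$ ranges over the blocks over $Sx^*$ in $Y$.

Let $\Delta(x^*)$ be the largest of these squares over all choices of $Y,Y',B$. There are at most $M$ choices of $Y'$, so $\mathbb E\,\Delta(x^*)\le M^{-11}n^2$. The value $\Delta(x^*)$ depends only on $\operatorname{tp}(S'x^*)$. Under either hypothesis on $x$, this type equals $\operatorname{tp}(S'x)$ with probability at least $1/M$. Hence $\Delta(x)\le M^{-10}n^2$. Take square roots, sum over the at most $M$ blocks in $Z$, and divide by $|Y'|\ge n/M$. $\square$

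**Corollary 4.4.**

(a) *Let $S\subseteq S'$ and let $x$ be free over $S'$. A block over $Sx$ and a block over $S'$ that lie in the same block over $S$ share more than $M$ vertices.*

(b) *If $x\in\operatorname{acl}(S)$, the blocks over $S$ and over $Sx$ coincide.*

(c) *If $(x,y)$ is independent over $S$, then $|\operatorname{bl}(y/Sx)|\ge|\operatorname{bl}(y/S)|/L$.*

*Proof.* In (a), the intersection has size at least $(1/M-\eta)n/M$. For (b), take $S'=Sx$ and $Z=Y'$. Then $|Y'|\ge(1-\eta)|Y|$, so $Y$ contains only one block over $Sx$, and all vertices of $Y$ are free over $Sx$.

Suppose that (c) fails. Choose an independent tuple $(x_1,\dots,x_{2\lambda})$ over $S$ whose entries have the type of $x$ over $Sy$. Put $Y_0=\operatorname{bl}(y/S)$. Using (a), choose a block $Y_i$ over $Sx_1\cdots x_i$ inside $Y_{i-1}\cap\operatorname{bl}(y/Sx_i)$. Lemma 4.3 gives $|Y_i|\le(2/L)|Y_{i-1}|$. Then $|Y_{2\lambda}|<n/M$, which is impossible. $\square$

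### 4.2 Cells and lines

Let $(x,y)$ be independent over $S$. The *cell* of $(x,y)$ over $S$ is the set $\Gamma$ of vertices in $\operatorname{bl}(y/S)$ that have the type of $y$ over $Sx$. It is a union of blocks over $Sx$. It is also a congruence class within a class over $Sx$, so its size is odd. Its *density*
$$\delta(x,y/S)=|\Gamma|/|\operatorname{bl}(y/S)|$$
depends only on $\operatorname{tp}(Sxy)$ and is at least $1/L$ by Corollary 4.4(c).

Suppose that $(x,y)$ is also independent over $S'\supseteq S$, and put $Y'=\operatorname{bl}(y/S')$. If $y'\in\Gamma\cap Y'$ is free over $S'x$, then the cell of $(x,y')$ over $S'$ lies in $\Gamma\cap Y'$. Distinct such cells are disjoint. By Lemma 4.3,
$$\text{the densities of these cells over }S'\text{ sum to at most }\delta(x,y/S)+\eta.\tag{4}$$

We now use parity to find a dependence between vertices.

**Lemma 4.5.** *There is a tuple $P$ of length at most $2\lambda+1$ such that $\operatorname{acl}(P)$ contains a vertex outside $P$.*

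*Proof.* Suppose not. Let $\delta_s$ be the least density of a cell over a tuple of length at most $s$. The set $V$ is a block over the empty tuple, so $\delta_0\le1/2$. Since $(2/3)^{2\lambda}<1/L$, there is some $s<2\lambda$ with $\delta_{s+1}\ge\frac23\delta_s$.

Let the cell $\Gamma$ of $(x,y)$ over $S$ attain $\delta_s$, and put $Y=\operatorname{bl}(y/S)$. Choose $z\in Y\setminus\Gamma$ with $z\ne x$. By our assumption, $Y\setminus\{z\}$ is partitioned into blocks $Y_1,\dots,Y_r$ over $Sz$. All blocks have odd size, so $r$ is even.

Also by assumption, $x$ is free over $Sz$ and every vertex of $\Gamma$ is free over $Szx$. By Corollary 4.4(a), each $\Gamma\cap Y_i$ is therefore a nonempty union of cells over $Sz$. Two such cells would have total density at least $\frac43\delta_s>\delta_s+\eta$, contrary to (4). So each $\Gamma\cap Y_i$ is a single cell and has odd size. Then $|\Gamma|$ is even, a contradiction. $\square$

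We say that a tuple *determines* a vertex if the class of that vertex over the tuple is a singleton.

**Lemma 4.6.** *There are a tuple $S_0$ of length at most $8\lambda$ and vertices $a,b,c$ such that any two of them are independent over $S_0$ and, together with $S_0$, determine the third.*

*Proof.* Take a shortest tuple $P$ as in Lemma 4.5. The hypothesis on valencies gives $\operatorname{acl}(v)=\{v\}$ for every vertex $v$, so we can write $P=Sab$. Put $Q=\operatorname{acl}(P)\setminus S$ and choose $c\in Q\setminus\{a,b\}$. By minimality, any two distinct $z,z'\in Q$ are independent over $S$. Thus $\operatorname{acl}(Szz')=\operatorname{acl}(P)$.

We claim that $|Q|\le L^2$. Let $Y$ be a block over $S$. By two applications of Corollary 4.4(c), the set $Y^\circ=Y\setminus\operatorname{acl}(P)$ consists of at most $L^2$ blocks over $P$. By Corollary 4.4(b), each vector $s_z$ with $z\in Q$ is constant on each of these blocks.

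For distinct $z,z'\in Q$, apply Lemma 4.3 to the empty tuple, its extension $Sz'$, and the set $N^+(z)$. It shows that $s_z$ has mean $O(\eta)$ on each block over $Sz'$, where $s_{z'}$ is constant. So the restrictions of $s_z$ and $s_{z'}$ to $Y^\circ$ are $\pm1$ vectors with inner product $O(\eta)|Y^\circ|$. Since $|Q|\le M$, the Gram matrix of these restrictions is strictly diagonally dominant. They are thus linearly independent, which proves the claim.

The class of each of $a,b,c$ over $S$ and the other two lies in $Q$. Suppose that one of these classes, say that of $c$, has two elements $z,z'$. We have seen that $s_z$ and $s_{z'}$ differ on more than $M$ vertices. Choose such a vertex $w$ that is free over $Sab$. The class splits over $Swab$. Replace $c$ by a member of a smallest part, and replace $S$ by $Sw$.

The triple stays pairwise independent, one of the three class sizes is at least halved, and the other two do not grow. After at most $3\log L^2=6\lambda$ such steps, all three classes are singletons. $\square$

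Fix $S_0$. A *line* is a triple with the type of this $(a,b,c)$ over $S_0$. By (T2), a pair with the type of two entries of a line extends to a unique line.

### 4.3 A symmetric pair

Vertices $u,u^*$ are *linked over $S$* if $Su$ determines $u^*$ and $Su^*$ determines $u$. The pairs with the type of $(u,u^*)$ over $S$ then form a bijection between two classes. By (T2), this bijection preserves equality of types of tuples over every extension of $S$, and so it maps blocks to blocks. Hence the density of a cell does not change when either vertex of the pair is replaced by a linked one.

Call an independent pair $(u,v)$ over $S$ *stable* if the following holds for every vertex $z$. Suppose that $(\tilde u,\tilde v)$ and $(\tilde u,\tilde v')$ have the type of $(u,v)$ over $S$ and are both independent over $Sz$. If $\tilde v,\tilde v'$ lie in one block over $Sz$, then they have the same type over $Sz\tilde u$.

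**Lemma 4.7.** *There are a tuple $S\supseteq S_0$ of length at most $34\lambda$ and a line $(a,b,c)$ such that the pairs $(b,c)$, $(b,a)$ and $(c,a)$ are independent and stable over $S$.*

*Proof.* Let $\delta_s$ now be the least value of $\delta(x,y/S_1)$ under the following conditions: $S_1$ extends $S_0$ by at most $s$ entries, and $x,y$ lie in one block over $S_0$ that consists of first entries of lines. As before, there is some $s\le26\lambda-13$ with $\delta_{s+13}\ge\frac23\delta_s$. Let $S_1,x,y$ attain $\delta_s$, and put $A=\operatorname{bl}(x/S_0)$. Choose a line $(a,b,c)$ with $a\in A$ and $(a,b)$ independent over $S_1$.

We build $S$ by appending vertices to $S_1$. Call a vertex *new* if it is free over all vertices chosen so far.

*Claim.* Let $u\in\{a,b,c\}$. Let $S^*\supseteq S_0$ consist of vertices chosen so far, let $u$ be free over $S^*$, and let $W\subseteq A$ be a block over $S^*$. By appending at most two new vertices, we can link $u$ to some $u^*\in W$ that is free over the earlier choices.

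Suppose first that $u\in\{b,c\}$. By Corollary 4.4(a), there is a new vertex $u^*\in W\cap\operatorname{bl}(a/S_0u)$. Then $u^*$ and $u$ lie on a line, and we append its third entry $z$. This vertex is free over the choices made before $u^*$, because $S_0uz$ determines $u^*$. If $u=a$, first choose a line $(a,b_1,c_1)$ with $b_1$ new and append $c_1$. This links $a$ to $b_1$, which we then treat like $b$. The claim follows.

For each of the three pairs $(u,v)$, first link $u$ to some $u^*\in\operatorname{bl}(x/S_1)$. Choose $y^*$ such that $(u^*,y^*)$ has the type of $(x,y)$ over $S_1$. Then $y^*\in A$, and $v$ is free over $S_1u^*$. So we can link $v$ to some $v^*\in\operatorname{bl}(y^*/S_1u^*)$.

In total we append at most $12$ vertices. As they are new, the three pairs remain independent over the resulting tuple $S$. Each pair is linked entrywise to a pair with the type of $(x,y)$ over $S_1$.

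Now let $\tilde u,\tilde v,\tilde v',z$ be as in the definition of stability. By linking and (4), we have $\delta(\tilde u,\tilde v/S)\le\delta_s+\eta$. By linking and the choice of $s$, the cells of $(\tilde u,\tilde v)$ and $(\tilde u,\tilde v')$ over $Sz$ both have density at least $\frac23\delta_s$. Since $\frac43\delta_s>\delta_s+2\eta$, they coincide by (4). $\square$

*Proof of Theorem 4.1.* Take $S,a,b,c$ from Lemma 4.7. We write $u\equiv v$ if the tuples $u,v$ have the same type over $S$. Make the following choices.

1. Choose $e\in\operatorname{bl}(a/S)$ free over $Sabc$, and put $S'=Sabce$.
2. Choose $b'$ free over $S'$ with $ab'\equiv ab$, and let $c''$ satisfy $ab'c''\equiv abc$. Then $c''$ is also free over $S'$.
3. By Corollary 4.4(a), choose $c'\in\operatorname{bl}(c''/Sb')\cap\operatorname{bl}(c''/S')$ free over $S'b'$.
4. Let $a'$ satisfy $a'b'c'\equiv abc$.

The triple $(a,b',c')$ is independent over $S$. The vertex $a'$ is free over $Sbcb'$, since $c'$ is free over this tuple and $Sb'a'$ determines $c'$. In particular $a'\ne a$. We show that $aa'\equiv a'a$.

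Let $z\in\{b,c,e\}$. The pairs $(b',c')$ and $(a,b')$ are independent over $Sz$, and hence so is $(b',c'')$. The vertices $c',c''$ lie in one block over $Sz$. As $(b,c)$ is stable, $b'c'$ and $b'c''$ have the same type over $Sz$. The same then holds for the vertices $a'$ and $a$ that they determine. Thus
$$ba'\equiv ba,\qquad ca'\equiv ca,\qquad a'\in\operatorname{bl}(e/S)=\operatorname{bl}(a/S).$$

By (T2), there is a vertex $w$ with $abcw\equiv a'b'c'a$. It is free over $Sbc$ and lies in $\operatorname{bl}(a/S)$. Moreover,
$$bw\equiv b'a\equiv ba,\qquad cw\equiv c'a\equiv c''a\equiv ca.$$

By Corollary 4.4(a), choose $w'\in\operatorname{bl}(w/Sb)\cap\operatorname{bl}(a'/Sc)$ free over $Sbc$. Stability of $(c,a)$, applied with $z=b$, shows that $w$ and $w'$ have the same type over $Sbc$. Stability of $(b,a)$, applied with $z=c$, shows the same for $w'$ and $a'$. Since $Sbc$ determines $a$, we conclude that
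$$aa'\equiv aw\equiv a'a.$$
Exactly one of $aa'$ and $a'a$ is an arc, so this contradicts (T1). Hence (H) is false. $\square$

## 5 Computing isomorphism of arbitrary tournaments

### 5.1 Encased sets

Let $\Omega$ be a set associated with $T$ and $\Omega'$ its counterpart for $T'$, so that every isomorphism $T\to T'$ induces a bijection $\Omega\to\Omega'$. We call $\Omega$ *encased* once we have computed a solvable coset containing all these bijections, or have found that no isomorphism exists.

We may also prescribe the image of a tuple or set. Invariance then refers to the isomorphisms that respect this choice, and we combine the resulting cosets over all possible images. Generating sets are kept small by the Schreier–Sims algorithm. A *call* computes the isomorphisms between two tournaments. Calls on tournaments of different orders are answered immediately.

**Lemma 5.1.** *The following steps take time polynomial in $n$ and the sizes of the sets involved.*

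(a) *A disjoint union of encased sets can be encased.*

(b) *An invariant family of subsets of an encased set can be encased. So can the image of an encased set under an invariant map.*

(c) *Let $f:\Omega_1\to\Omega$ be invariant, let $\Omega$ be encased, and let every fiber of $f$ carry an invariantly defined tournament. Then $\Omega_1$ can be encased using the $|\Omega|^2$ calls that compare fibers for $T$ with fibers for $T'$.*

(d) *If $V(T)$ is encased, then $\operatorname{Iso}(T,T')$ can be computed.*

*Proof.* For (a), take the direct product. Parts (b) and (d) follow from Lemma 2.2, where an image is identified with the family of nonempty fibers.

For (c), use the calls to color $\Omega$ and $\Omega'$ by the isomorphism types of the fibers. If some fiber has no isomorphic partner, there is no isomorphism. Otherwise pass to the color-preserving subcoset. Take all bijections $\Omega_1\to\Omega_1'$ that induce a member of this subcoset and restrict to isomorphisms on the fibers. They form a coset, whose group is generated by lifts of the given generators and by the automorphisms of the fibers. This group is an extension of solvable groups and hence solvable. $\square$

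A family of disjoint vertex sets of odd size carries a *majority tournament*, in which two sets are joined in the direction of most arcs between them. The next lemma is essentially from [1, 9].

**Lemma 5.2.** *Let $\mathcal P$ be an invariant partition of $V(T)$ into sets of odd size. Let $R$ be an invariant relation that induces a strongly connected digraph on $\mathcal P$, and suppose that every $R(v)$ meets at most $k$ parts. Given the isomorphisms between the parts of $T$ and those of $T'$, we can compute $\operatorname{Iso}(T,T')$ in polynomial time with polynomially many calls of order at most $k$.*

*Proof.* Fix a part and try all its images. Let $\mathcal P_i$ consist of the parts reachable from it in at most $i$ steps. Then $\mathcal P_0$ is encased.

If $\mathcal P_i$ is encased, then so is its union $U$, by (c). Using (c) with majority tournaments, we encase the set of pairs $(v,P)$ where $v\in U$ and the part $P$ meets $R(v)$. Now (a) and (b) encase $\mathcal P_{i+1}$. After at most $n$ rounds, $V(T)$ is encased and (d) applies. $\square$

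### 5.2 The overall algorithm

Fix $\varepsilon>0$. For tournaments of order $n$, put
$$\lambda=\bigl\lfloor(\tfrac12\log n)^{1/(3+\varepsilon)}\bigr\rfloor,$$
and define $L,M,K$ as in Theorem 4.1.

**Algorithm 1.** If $n$ is below a suitable constant, use brute force. Otherwise compute all types, and return $\emptyset$ if their multiplicities differ in $T$ and $T'$. Then execute the first applicable step and finish with Lemma 5.1(d).

1. *There are several vertex types.* Recurse on corresponding classes and apply Lemma 5.1(a).
2. *Some off-diagonal color is disconnected.* Recurse on the majority tournament of its components and on all pairs of components. Apply Lemma 5.1(c).
3. *Some off-diagonal color has valency less than $n/L$.* Apply Lemma 5.2 to this color and the partition into singletons, answering the calls recursively.
4. *Otherwise,* find $S$ and $Z$ as in Theorem 4.1. For each tuple $S'$ of $T'$ with the type of $S$, prescribe $S\mapsto S'$ and do the following.
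   - Encase $Z$ by a recursive call on $T[Z]$ and its counterpart.
   - Encase the family of traces $N^+(v)\cap Z$, for $v\notin Z$, by Lemma 5.1(b).
   - Encase $V\setminus Z$ by Lemma 5.1(c), recursing on the sets of vertices with a common trace. Then encase $V$ by Lemma 5.1(a).

**Theorem 5.3.** *For every $\varepsilon>0$, the isomorphisms between two tournaments of order $n$ can be computed deterministically in time $n^{O((\log n)^{2/3+\varepsilon})}$.*

*Proof.* *(Correctness)* We select the same types in both tournaments, so all constructions are invariant. The components in Step 2 have odd size by (1). In Steps 3 and 4, every off-diagonal color is strongly connected, and so there is no nontrivial congruence. Thus Lemma 5.2 applies in Step 3 and Theorem 4.1 applies in Step 4.

To find $S$ and $Z$, we run through all $S$ and add up classes of size less than $n/M$, largest first, until their union has more than $M$ elements. If a suitable union exists over $S$, this finds one.

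*(Running time)* We first bound the calls in Step 4. There the scheme on $V$ is $L$-gapped, and all pairs of distinct vertices are far. By Lemma 3.2, $|\langle s_z,s_{z'}\rangle|\le M^{-50}n$ for $z\ne z'$. Let $U\subseteq V\setminus Z$ be a set of vertices with a common trace. A suitable signed sum of the vectors $s_z$, for $z\in Z$, equals $|Z|$ on $U$. Estimating its squared norm gives
$$|U||Z|^2\le n|Z|+M^{-50}n|Z|^2 .$$
So $|U|\le2n/M$, and all calls in Step 4 have order at most $2n/M$.

Put $\theta=2-1/(3+\varepsilon)$. We show by induction that, for a large constant $C$, the recursion tree has at most $f(n)=2^{C(\log n)^\theta}$ nodes. Write $f(n)=n^r$. Then $r\ge3$, and $f(m)\le m^r$ for $m\le n$. In Step 1, with classes of sizes $n_i$, we have $1+\sum_i n_i^r\le n^r$. In Step 2, with $m\ge3$ components of size $b\ge3$, we have $1+m^r+m^2b^r\le n^r$.

In Step 3 put $j=1$, and in Step 4 put $j=\lambda$. In both steps there are $n^{O(j)}$ calls, each of some order $n'$ with $\log n'\le\log n-j\lambda/2$. Hence
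$$(\log n')^\theta\le(\log n)^\theta-\tfrac12j\lambda(\log n)^{\theta-1}=(\log n)^\theta-\Omega(j\log n).$$
For large $C$, this saving exceeds the cost of the branching.

Each node takes time $n^{O(\lambda)}$ apart from its calls. Since $\theta-1\le2/3+\varepsilon$, the theorem follows. $\square$

## 6 Isomorphism of tournaments of bounded VC dimension

In this section we use types with $K=3$, and we assume $d\ge1$.

**Lemma 6.1.** *Let $T$ have VC dimension at most $d$, and let all its vertices have the same type. For every congruence $E\ne V^2$ there is a color $R\not\subseteq E$ such that each $R(v)$ meets at most $2^{O(d)}$ classes of $E$.*

*Proof.* For any color $R$, the classes of $E$ cut the sets $R(v)$ into pieces of one fixed size. So it suffices to prove the bound for a single $v$.

Let $E'$ be minimal among the congruences not contained in $E$. Let $X$ be one of its classes, and put $N=|X|$. If $N<8$, any color in $E'\setminus E$ will do, so assume $N\ge8$.

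Take a maximal set of vertices whose out-neighborhoods in $T[X]$ pairwise differ in at least $\lceil N/16\rceil$ elements. By Lemma 2.1 it has size $2^{O(d)}$. Thus $X$ splits into $2^{O(d)}$ groups, within which out-neighborhoods differ in fewer than $N/8$ elements. For $x,y$ in one group, the vectors $s_x,s_y$ of $T[X]$ have inner product at least $N-2-N/4\ge N/2$.

As $T[X]$ is regular, the rows $s_x/\sqrt{N-1}$ form an embedding of the scheme on $X$. It satisfies the hypothesis of Lemma 3.1 with $\gamma=1/2$ and $L=2^{O(d)}$. Let $\psi$ be the resulting embedding.

The congruence $\psi_x=\psi_y$ extends to a congruence strictly contained in $E'$. By minimality, it is contained in $E$. So the least distance $\rho$ between $\psi_x$ and $\psi_y$, over all $(x,y)\in X^2\setminus E$, is positive. Let $R$ be the color of a pair attaining it.

Fix $v\in X$, and pick one vertex of $R(v)$ from each class of $E$ that it meets. The corresponding rows have distance $\rho$ from $\psi_v$ and pairwise distances at least $\rho$. By Lemma 3.1, there are at most $2^{O(d)}$ of them. $\square$

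**Theorem 6.2.** *If $T$ has VC dimension at most $d$, then $\operatorname{Iso}(T,T')$ can be computed in polynomial time with polynomially many calls on tournaments of order $2^{O(d)}$. The polynomials do not depend on $d$, and the algorithm need not know $d$.*

*Proof.* The case $n=1$ is trivial. Otherwise compute the types, and return $\emptyset$ if they distinguish $T$ from $T'$. If there are several vertex types, recurse on corresponding classes and apply Lemma 5.1(a) and (d).

If there is only one vertex type, start with the equality relation $E$. Choose a color $R\not\subseteq E$ for which $R(v)$ meets as few classes of $E$ as possible. If $E\cup R$ is disconnected, replace $E$ by the congruence given by its components, and repeat.

We end with a congruence $E$ that has $m\ge2$ classes, all of odd size $n/m$, and a color $R$ that connects them strongly. By Lemma 6.1, each $R(v)$ meets at most $2^{O(d)}$ classes. We recursively solve the $m^2$ instances formed by a class in $T$ and a class in $T'$, and then apply Lemma 5.2.

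The first tournament of every recursive instance is a subtournament of $T$, so its VC dimension is at most $d$. Since $1+\sum_i n_i^3\le n^3$ for a proper partition, and $1+m^2(n/m)^3\le n^3$, the recursion has at most $n^3$ nodes. $\square$

Answering the calls by Theorem 5.3 gives our main result.

**Theorem 6.3.** *For every $\varepsilon>0$, given two vertex- and arc-colored tournaments $T,T'$ of order $n$, one of which has VC dimension at most $d$, we can compute $\operatorname{Iso}(T,T')$ deterministically in time $2^{O(d^{5/3+\varepsilon})}n^{O(1)}$.* $\square$

**Corollary 6.4.** *Isomorphism of tournaments of VC dimension $d$ can be decided in time $2^{O(d)}n^{O(1)}$ if and only if tournament isomorphism is in P.*

*Proof.* One direction follows from $d\le\log n$. The other follows from Theorem 6.2, because computing the isomorphisms between tournaments reduces in polynomial time to deciding isomorphism (see [15, Section 2]). $\square$

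## References

[1] V. Arvind, I. Ponomarenko, G. Ryabov. Isomorphism testing of $k$-spanning tournaments is fixed parameter tractable. *Art Discrete Appl. Math.* 8(2), 2025.

[2] L. Babai. Graph isomorphism in quasipolynomial time. *STOC 2016*, 684–697.

[3] L. Babai, E. M. Luks. Canonical labeling of graphs. *STOC 1983*, 171–183.

[4] M. Blum, M. Luby, R. Rubinfeld. Self-testing/correcting with applications to numerical problems. *J. Comput. Syst. Sci.* 47, 549–595, 1993.

[5] J.-Y. Cai, M. Fürer, N. Immerman. An optimal lower bound on the number of variables for graph identification. *Combinatorica* 12, 389–410, 1992.

[6] G. Chen, I. Ponomarenko. *Coherent Configurations*. Central China Normal University Press, 2019.

[7] G. Cherlin, E. Hrushovski. *Finite Structures with Few Types*. Princeton University Press, 2003.

[8] W. Feit, J. G. Thompson. Solvability of groups of odd order. *Pacific J. Math.* 13, 775–1029, 1963.

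[9] M. Grohe, D. Neuen. Isomorphism for tournaments of small twin width. *ICALP 2024*, 78:1–78:20.

[10] M. Hajiaghayi, M. JafariRaviz. Deterministic $n^{O(\log n)}$ graph isomorphism algorithm via inherited decompositions. arXiv:2611.01399, 2026.

[11] D. Haussler. Sphere packing numbers for subsets of the Boolean $n$-cube with bounded Vapnik–Chervonenkis dimension. *J. Combin. Theory Ser. A* 69, 217–232, 1995.

[12] G. Ivanyos, M. Karpinski, N. Saxena. Schemes for deterministic polynomial factoring. *ISSAC 2009*.

[13] G. L. Miller. Isomorphism of graphs which are pairwise $k$-separable. *Information and Control* 56, 21–33, 1983.

[14] D. Neuen. FPT isomorphism test for $F$-free tournaments. arXiv:2609.24804, 2026.

[15] S. Raßmann, P. Schweitzer. Isomorphism of tournaments with bounded VC dimension. arXiv:2608.14486, 2026.

[16] T. Tao. Expanding polynomials over finite fields of large characteristic, and a regularity lemma for definable sets. *Contrib. Discrete Math.* 10, 22–98, 2015.
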